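\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[authoryear]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{The optimal rate of uniform Gaussian approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how closely the distribution of a statistic of $n$ i.i.d.\ mean-zero vectors in $\R^d$ can match the Gaussian distribution with their covariance or correlation matrix. The error is measured uniformly over hyperrectangles and over distributions whose coordinates have variances bounded below and $m$th moments bounded above. For every $m>2$, $n\geq1$ and $d\geq2$, the smallest possible error is of exact order
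\[
 \min\Big\{1,\ \frac{\log^{3/2-1/m}(d)}{n^{1/2-1/m}}\Big\},
\]
with or without randomization. Hence Kock's necessary condition $\log(d)=o(n^{(m-2)/(3m-2)})$ is sufficient for all $m>2$, as he conjectured. Quantile-winsorized means attain this barrier. The upper bounds come from an optimal Berry--Esseen inequality over hyperrectangles for bounded summands with arbitrary covariance. It removes the last logarithmic factor from a bound of Chernozhukov, Chetverikov, Kato and Koike.
\end{abstract}

\section{Introduction}
This article finds the best rate at which any statistic can obey a uniform Gaussian approximation under coordinatewise moment bounds.

Consider i.i.d.\ centered vectors $X_1,\ldots,X_n$ in $\R^d$ with distribution $P$, covariance matrix $\Sigma$ and correlation matrix $\Sigma_0$. We write $\gamma_A=\mathsf N_d(0,A)$, and $\mc H_d$ for the closed, possibly unbounded, hyperrectangles in $\R^d$. A statistic $T_n$ with values in $\R^d$ has approximation error
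\[
 \rho_n(T_n,A):=\sup_{H\in\mc H_d}\big|P^{\otimes n}(T_n\in H)-\gamma_A(H)\big|.
\]

For $S_n=n^{-1/2}\sum_iX_i$, the study of this error in high dimensions goes back to \citet{CCK13,CCK17}. Suppose that the coordinates have unit variance and are bounded by $B$. If $\Sigma$ is uniformly nondegenerate, \citet{CCK23} obtained the optimal order $B\log^{3/2}(d)/\sqrt n$ up to a factor $\log(n)$, which \citet{AL26} removed. For unrestricted $\Sigma$, the power $n^{-1/4}$ of \citet{CCKK22} was improved to $n^{-1/3}$ by \citet{GZ26}, and to $n^{-1/2}$ by \citet{LM26} and \citet{CCKK26}, in each case up to logarithms. The last of these bounds is the strongest. It exceeds the optimal order by a factor of at most $C\sqrt{\log(n)}$, and Conjecture~1 of that paper asks whether the factor can be removed.

When only $m$ moments are bounded, approximation fails in polynomial dimension for $S_n$ \citep{ZW17,KP24} and for self-normalized sums \citep{SZ26}. Exponential dimensions become possible after clipping \citep{LW17}, trimming \citep{Res24} or winsorizing \citep{KP25}. \citet{Kock26} showed that no statistic, randomized or not, admits a uniform approximation unless
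\begin{equation}\label{eq:barrier}
 \log(d)=o\big(n^{(m-2)/(3m-2)}\big).
\end{equation}
He also showed that \eqref{eq:barrier} suffices for winsorized means when $m\leq4$. For $m>4$ his sufficient condition is more restrictive by a factor $\log^{m/(3m-2)}(n)$. He conjectured that this factor is unnecessary, and noted that this would follow from the conjecture of \citet{CCKK26}. His lower bound says when the error cannot vanish, but not how fast it can vanish otherwise. We therefore ask:
\begin{quote}
\emph{For given $n$, $d$ and $m$, what is the smallest worst-case error that a statistic can achieve?}
\end{quote}
Theorems~\ref{thm:lower} and~\ref{thm:clip} show that, for both targets $\gamma_\Sigma$ and $\gamma_{\Sigma_0}$, the answer is $1\wedge r_{n,d}$ up to constants, where
\begin{equation}\label{eq:rate}
 r_{n,d}:=\log(d)\Big(\frac{\log(d)}{n}\Big)^{\frac12-\frac1m}.
\end{equation}
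This holds for all $m>2$, $n\geq1$ and $d\geq2$. Since $r_{n,d}\to0$ is the same as \eqref{eq:barrier}, the barrier is sharp for every $m$. Theorem~\ref{thm:wins} shows that winsorized means attain it, which proves Kock's conjecture. Both upper bounds rest on Theorem~\ref{thm:clt}, which removes the extra factor from the bound of \citet{CCKK26} in all dimensions.

\section{The setting}
We adopt the framework of \citet{Kock26}. The numbers $m>2$ and $0<b_1<b_2$ are fixed. The class $\mc P_d$ consists of the distributions on $\R^d$ under which each coordinate has variance at least $b_1^2$ and centered $m$th absolute moment at most $b_2^m$. Its mean-zero members form $\mc P_d^0$. Correlations are unrestricted.

A procedure is a Markov kernel $\mathsf K_n$ from $(\R^d)^n$ to $\R^d$ that does not depend on $P$. Its output has distribution $\mathsf K_nP^{\otimes n}$. Ordinary statistics are the deterministic kernels. For $\Gamma\in\{\Sigma,\Sigma_0\}$ we put
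\[
 \Delta_{n,d}(\mathsf K_n,\Gamma):=\sup_{P\in\mc P_d^0}\ \sup_{H\in\mc H_d}
 \big|(\mathsf K_nP^{\otimes n})(H)-\gamma_{\Gamma(P)}(H)\big|.
\]
Throughout, $n\geq1$ and $d\geq2$. Inequalities between vectors are coordinatewise, $\one$ is the vector of ones, and $\phi_{\alpha,\beta}(x)=\alpha\vee(x\wedge\beta)$ for $\alpha\leq\beta$.

\section{A lower bound of order $1\wedge r_{n,d}$}
\begin{theorem}\label{thm:lower}
There is a constant $c>0$, depending only on $b_1,b_2$ and $m$, such that for all $n\geq1$, $d\geq2$, $\Gamma\in\{\Sigma,\Sigma_0\}$ and all procedures $\mathsf K_n$,
\[
 \Delta_{n,d}(\mathsf K_n,\Gamma)\geq c\,(1\wedge r_{n,d}).
\]
The bound remains true if $\mc H_d$ is replaced by the class of lower orthants.
\end{theorem}
Thus heavy tails rule out the rate $n^{-1/2}$ for every procedure, already when $d=2$.

\subsection{Sketch of proof of Theorem~\ref{thm:lower}}
We use Kock's construction, in which rare perturbations are added in blocks to common signs. He bounds the total variation distance between two hypotheses. That distance decays like a negative power of $d$, and for small $d$ it exceeds the error we wish to detect. We therefore add unperturbed coordinates and consider a set $E$, the difference of two nested orthants, whose Gaussian probability is itself of order $r_{n,d}$. Because $\mathsf K_n(E,\cdot)$ is nonnegative, its expectations can be compared multiplicatively by the Cauchy--Schwarz inequality, in the spirit of \citet{BL96}. The squared likelihood ratio that arises is a combination of likelihood ratios of other members of $\mc P_d^0$, where the procedure must also be accurate. This leaves no additive error. Appendix~\ref{app:lower} has the details.

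\section{Gaussian approximation for bounded summands}
\begin{theorem}\label{thm:clt}
Let $\xi_1,\ldots,\xi_n$ be independent centered random vectors in $\R^d$ with $\|\xi_i\|_\infty\leq\delta$ almost surely. Suppose that the covariance matrix $\Sigma$ of $W=\sum_i\xi_i$ has unit diagonal. Let $Z\sim\gamma_\Sigma$ and $\g:=\E\|Z\|_\infty$. Then, for an absolute constant $C$,
\[
 \sup_{H\in\mc H_d}\big|\P(W\in H)-\gamma_\Sigma(H)\big|\leq C\delta\,\g\log(d).
\]
\end{theorem}
The matrix $\Sigma$ may be singular. Theorem~1 of \citet{CCKK26} gives this bound multiplied by $\sqrt{D}$, where $D=1+\log_+\{1/(\delta\sqrt{\log(ed)})\}$, and their supplement lowers the factor to $\sqrt{D\wedge\log(ed)}$. Theorem~\ref{thm:clt} answers the question in their Conjecture~1 affirmatively. Their Theorem~4 shows that the order $\delta\g\log(d)$ cannot be improved. As $\g\leq C\sqrt{\log(d)}$, observations with unit variances and entries bounded by $B$ satisfy
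\[
 \rho_n(S_n,\Sigma)\leq CB\log^{3/2}(d)/\sqrt n .
\]

\subsection{Sketch of proof of Theorem~\ref{thm:clt}}
Let $F$ be a smooth approximation to the indicator of the complement of an orthant, convolved with $\gamma_{s\Sigma}$. Its partial derivatives $\psi_j$ are positive and log-concave. Along the interpolation from $W$ to $Z$, the error is controlled by $\delta(\mc I+\mc J)$, where
\[
 \mc I[v]=\sum_j\psi_j\,(D\log\psi_j[v])^2,\qquad \mc J[v]=-\sum_j\psi_j\,D^2\log\psi_j[v,v].
\]
This is the facet sensitivity of \citet{LM26}. Bounding it for each $s$ separately costs one term for each dyadic scale of $s$, and so produces a logarithm.

The new step is to cancel $\mc I$ instead of bounding it. The heuristic is that a Fisher information integrates along the heat flow to an entropy, which should be paid for only once. We implement this by evaluating $F$ not at $x$ but at the solution $y$ of
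\[
 y_j=x_j+h\log\big(\kappa/\psi_j(y)\big),\qquad j=1,\ldots,d,
\]
where $|h|$ is a large multiple of $\delta$. This amounts to an infimal or supremal convolution of $F$. The resulting function is a super- or subsolution of the heat equation with margin of order $|h|\mc I$, and the margin absorbs the error $\delta\mc I$. The price is a single shift of the thresholds by about $|h|\log(d\kappa)$. The difference $\mc J-\mc I$ is an exact second derivative, and a Stein identity shows that its contribution is integrable in $s$.

On the range $s\geq a$ we need $\kappa=a^{-1/2}$, so the argument is sharp down to $a=d^{-12}$. Below that level we can afford to lose powers of $d$. There we use the dropout path of \citet{AL26}, with a Gaussian seed and Gaussian integration by parts as in \citet{CCKK26}. The proof is in Appendix~\ref{app:clt}.

\section{Attaining the lower bound}
\subsection{Clipped means}
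Let $B=(n/\log(d))^{1/m}$ and define $S_{n,C}\in\R^d$ by
\[
 S_{n,C,j}=n^{-1/2}\sum_{i=1}^n\phi_{-B,B}(X_{i,j}).
\]
Its studentized version $S_{n,C,S}$ divides $S_{n,C,j}$ by the empirical standard deviation of the values $\phi_{-B,B}(X_{i,j})$, $i\leq n$. Empirical variances use the divisor $n$, and a ratio with zero denominator is set to zero.

\begin{theorem}\label{thm:clip}
There is a constant $C$, depending only on $b_1,b_2$ and $m$, such that for all $n\geq1$ and $d\geq2$,
\[
 \Delta_{n,d}(S_{n,C},\Sigma)\vee\Delta_{n,d}(S_{n,C,S},\Sigma_0)\leq C\,(1\wedge r_{n,d}).
\]
Consequently, for every $m>2$ and $\Gamma\in\{\Sigma,\Sigma_0\}$,
\begin{equation}\label{eq:minimax}
 c\,(1\wedge r_{n,d})\leq\inf_{\mathsf K_n}\Delta_{n,d}(\mathsf K_n,\Gamma)\leq C\,(1\wedge r_{n,d}).
\end{equation}
\end{theorem}

\subsection{Winsorized means}
The clipping level depends on $m$ and is centered at the true mean. The following statistics of \citet{KP25} use neither in choosing their cutoffs. Let $X^*_{1,j}\leq\dots\leq X^*_{n,j}$ be the order statistics of coordinate $j$. For $\eps\in(0,1/2)$, let $X_{i,j}^{\eps}$ be $X_{i,j}$ clipped to the interval $[X^*_{\lceil\eps n\rceil,j},X^*_{\lfloor(1-\eps)n\rfloor+1,j}]$. Fix $\lambda,\lambda'>0$ and set
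\[
 \eps_n=\lambda\frac{\log(dn)}n,\qquad \eps_n'=\lambda'\frac{\log(d^2n)}n .
\]
With $\mu$ the mean of $P$, put
\[
 S_{n,W,j}=n^{-1/2}\sum_{i=1}^n\big(X_{i,j}^{\eps_n}-\mu_j\big),\qquad S_{n,W,S,j}=S_{n,W,j}/\tilde\sigma_j,
\]
where $\tilde\sigma_j^2$ is the empirical variance of the values $X_{i,j}^{\eps_n'}$, $i\leq n$.

\begin{theorem}\label{thm:wins}
Let $m>2$ and $\eps_n,\eps_n'<1/2$. There is a constant $C$, depending only on $b_1,b_2,m,\lambda$ and $\lambda'$, such that for all $P\in\mc P_d$,
\[
 \rho_n(S_{n,W},\Sigma)\vee\rho_n(S_{n,W,S},\Sigma_0)\leq C\,r_{n,dn}.
\]
In particular, both errors tend to zero uniformly over $\mc P_d$ under \eqref{eq:barrier}.
\end{theorem}
If $d\geq n^{a}$ for a fixed $a>0$, then $r_{n,dn}$ and $r_{n,d}$ have the same order, so winsorized means also attain the rate \eqref{eq:minimax}. Theorems~\ref{thm:clip} and~\ref{thm:wins} are proved in Appendix~\ref{app:upper}.

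\begin{remark}
The necessity of \eqref{eq:barrier} was proved by \citet{Kock26} already for the coordinate maximum, that is, for orthants with equal thresholds. Our lower bound also uses an orthant that leaves some coordinates free, and we do not claim the rate \eqref{eq:minimax} for that smaller class. We also do not treat contaminated samples.
\end{remark}

\section{Conclusion}
Under $m>2$ bounded moments, the optimal error of a uniform Gaussian approximation over hyperrectangles has order $1\wedge r_{n,d}$, for either target and in every dimension $d\geq2$. Condition \eqref{eq:barrier} is thus necessary and sufficient for all $m>2$. For bounded summands, the optimal Berry--Esseen bound holds without any assumption on the correlations.

\appendix
\numberwithin{equation}{section}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
Fix $\mathsf K_n$ and $\Gamma$. Let $\mathfrak e$ be the worst-case error of $\mathsf K_n$ over $\mc P_d^0$ and all lower orthants.

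\medskip\noindent\textbf{Step 1: The distributions.}
Let $k\geq1$ satisfy $k+k^3\leq d$, and let $h>0$ and $p\in[0,1)^k$. Take independent variables $V_u$, $R_{l,j}$ and $B_l$ for $u,l,j\leq k$, where $V_u$ and $R_{l,j}$ are Rademacher and $B_l$ is Bernoulli$(p_l)$. Let $P_p$ be the distribution of the vector with coordinates
\[
 b_1V_u\quad(u\leq k)\qquad\text{and}\qquad b_1V_u+hB_lR_{l,j}\quad(u,l,j\leq k),
\]
extended to $\R^d$ by repeating the first coordinate. By Minkowski's inequality, $P_p\in\mc P_d^0$ if $h\max_lp_l^{1/m}\leq b_2-b_1$. Put $s_l=h\sqrt{p_l}/b_1$. The Gaussian vector with the same covariance has coordinates $b_1Z_u$ and $b_1(Z_u+s_l\zeta_{l,j})$, where all $Z_u$ and $\zeta_{l,j}$ are independent standard normals.

For $t\geq0$, set $\tau=b_1t$ if $\Gamma=\Sigma$ and $\tau=t$ if $\Gamma=\Sigma_0$. Let
\[
 E=\{x:x_1,\ldots,x_k\leq\tau\}\setminus\{x:x\leq\tau\one\},\qquad\theta=\mathsf K_n(E,\cdot)\geq0 .
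\]
Write $G(p)=\gamma_{\Gamma(P_p)}(E)$. Since $E$ is the difference of two nested orthants,
\begin{equation}\label{eq:theta}
 \Big|\int\theta\,dP_p^{\otimes n}-G(p)\Big|\leq2\mathfrak e\qquad\text{whenever }P_p\in\mc P_d^0 .
\end{equation}
With $M=\max_uZ_u$, we have
\begin{equation}\label{eq:G}
 G(p)=\P(t-\Lambda<M\leq t),\qquad\Lambda=\max_{l,j}(s_l\zeta_{l,j}-t\epsilon_l).
\end{equation}
Here $\epsilon_l=0$ if $\Gamma=\Sigma$, and $\epsilon_l=(1+s_l^2)^{1/2}-1\leq s_l^2/2$ if $\Gamma=\Sigma_0$. Below we regard $\theta$ as a function of the $n$ independent copies of $(V,R,B)$, and compare the distributions of these copies.

\medskip\noindent\textbf{Step 2: Two coordinates.}
Take $k=1$, $t=0$ and $h=\min(b_1,b_2-b_1)n^{1/m}$. Then $G(p)=\arctan(h\sqrt p/b_1)/(2\pi)$. Let $p_2=1/(2n)$, $p_1=p_2/25$ and $s=h\sqrt{p_2}/b_1\leq1$.

An outcome in which all $n$ Bernoulli variables vanish is at most as likely under $p_1$ as under $p=0$. For any other outcome, the ratio of the probabilities under $p_1$ and $p_2$ is at most $(p_1/p_2)(1-p_2)^{-n}\leq2/25$. As $\theta\geq0$, \eqref{eq:theta} yields
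\[
 \frac s{40}-2\mathfrak e\leq G(p_1)-2\mathfrak e\leq2\mathfrak e+\frac2{25}\Big(\frac s{2\pi}+2\mathfrak e\Big).
\]
Hence, for all $n$ and all $d\geq2$,
\begin{equation}\label{eq:twodim}
 \mathfrak e\geq s/400\geq c\,n^{1/m-1/2}.
\end{equation}

\medskip\noindent\textbf{Step 3: Gaussian probabilities for large $k$.}
Let $k$ exceed a large absolute constant. Put $q=\log(k)$ and define $t$ by $\Phi(t)=1-1/k$, so that $\sqrt q\leq t\leq\sqrt{2q}$. The density $k\Phi'\Phi^{k-1}$ of $M$ is at most $C\sqrt q$ everywhere. By Mills' ratio, it is at least $c\sqrt q$ on $[t-q^{-1/2},t]$.

Let $s=\max_ls_l$. Then $\E\Lambda_+\leq Cs\sqrt q$. In a block with $s_l=s$, we have $\max_j\zeta_{l,j}\geq\sqrt q$ with probability at least $1/2$. On that event $\Lambda\geq s\sqrt q/2$, provided that $sq\leq1$. So \eqref{eq:G} gives absolute constants $c_1,C_1>0$ with
\begin{equation}\label{eq:Gbounds}
 G(p)\leq C_1sq,\qquad\text{and}\qquad G(p)\geq c_1sq\ \text{ if }sq\leq1 .
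\end{equation}

\medskip\noindent\textbf{Step 4: Comparing four mixtures.}
Fix an absolute constant $K>1$ with $2C_1^2K^{-1/2}\leq c_1^2/2$. Suppose that $k\geq K$ and $q\leq n$, and set
\[
 p_0=\frac q{4K^2n},\qquad p_1=Kp_0,\qquad\chi=\frac{p_1^2}{p_0}+\frac{(1-p_1)^2}{1-p_0},\qquad p_2=\frac{p_1^2}{\chi p_0}.
\]
Then $1\leq\chi\leq1+2K^2p_0$. Hence $\chi^n\leq\sqrt k$ and $p_2\leq K^2p_0\leq q/n$. Choose the largest $h\leq(b_2-b_1)(n/q)^{1/m}$ for which $a:=qh\sqrt{p_1}/b_1\leq1$. All distributions below then lie in $\mc P_d^0$, and
\[
 a\geq c\min\big\{1,\ q(q/n)^{1/2-1/m}\big\}.
\]

Under $Q_0$ every block has rate $p_0$. The mixtures $Q_1$ and $Q_2$ change the rate of one uniformly chosen block to $p_1$ and $p_2$, respectively. The mixture $Q_{11}$ changes the rates of two distinct uniformly chosen blocks to $p_1$. The blocks are chosen once for the whole sample.

Let $L_l$ and $L_l'$ be the likelihood ratios, relative to $Q_0$, for changing the rate of block $l$ to $p_1$ and $p_2$. The definitions of $\chi$ and $p_2$ give $L_l^2=\chi^nL_l'$. Therefore
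\[
 \Big(\frac{dQ_1}{dQ_0}\Big)^2=\Big(\frac1k\sum_lL_l\Big)^2=\frac{k-1}k\,\frac{dQ_{11}}{dQ_0}+\frac{\chi^n}k\,\frac{dQ_2}{dQ_0}.
\]
By the Cauchy--Schwarz inequality for the measure $\theta\,dQ_0$,
\[
 \Big(\int\theta\,dQ_1\Big)^2\leq\int\theta\,dQ_0\cdot\Big(\int\theta\,dQ_{11}+k^{-1/2}\int\theta\,dQ_2\Big).
\]
On the components of $Q_0$, $Q_1$, $Q_{11}$ and $Q_2$, the quantity $sq$ is $aK^{-1/2}$, $a$, $a$ and at most $aK^{1/2}$, respectively. By \eqref{eq:theta}, \eqref{eq:Gbounds} and $k\geq K$,
\[
 (c_1a-2\mathfrak e)_+^2\leq(C_1K^{-1/2}a+2\mathfrak e)(2C_1a+4\mathfrak e).
\]
By the choice of $K$, this forces $\mathfrak e\geq ca$.

\medskip\noindent\textbf{Step 5: The choice of $k$.}
Let $k=\lfloor\min\{(d/2)^{1/3},e^n\}\rfloor$. If $k$ is large enough for Steps 3 and 4, then $q\geq c\min\{\log(d),n\}$, and so $\mathfrak e\geq c(1\wedge r_{n,d})$. Otherwise $d$ or $n$ is bounded by an absolute constant. In that case $1\wedge r_{n,d}\leq Cn^{1/m-1/2}$, and \eqref{eq:twodim} applies.\qed

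\section{Proof of Theorem~\ref{thm:clt}}\label{app:clt}
In this appendix $c$ and $C$ are positive absolute constants. Subscripts $j,k$ on functions denote partial derivatives. For a quadratic form we abbreviate $M[v]=M[v,v]$. Note that $\sqrt{2/\pi}\leq\g\leq C\sqrt{\log(d)}$. Define
\[
 \dist(V,V')=\sup_{z\in\R^d}|\P(V\leq z)-\P(V'\leq z)| .
\]
Replacing $\xi_i$ by $(\xi_i,-\xi_i)$ doubles $d$ and preserves $\g$, so it suffices to bound $\dist(W,Z)$.

We may also assume that $\Sigma$ is nonsingular. Indeed, replace $W$ by $\sqrt{1-\epsilon}\,W+\sqrt\epsilon\,R$, where $R$ is an additional summand with independent Rademacher coordinates, and let $\epsilon\to0$. The bound passes to the limit because $Z$ has a continuous distribution function. From now on, $Z$ is independent of all other variables.

\subsection{Gaussian boundary estimates and smoothing}
The first lemma uses normal cones, as in \citet{Naz03}. Let $N(t)=\P(Z\leq t)$ for $t\in\R^d$.

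\begin{lemma}\label{lem:gauss}
We have $0\leq N_j\leq1$, $N_{jk}\geq0$ for $j\neq k$, $\sum_k\Sigma_{jk}N_{jk}=-t_jN_j$ and $\sum_jN_j\leq C\g$. Moreover, for $L\geq\log(ed)$,
\begin{equation}\label{eq:ridge}
 \sum_j|t_j|N_j+\sum_{j<k}(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}\,N_{jk}\leq CL\big[N(t+L^{-1/2}\one)-N(t)\big]+Ce^{-5L}.
\end{equation}
\end{lemma}
\begin{proof}
For $J=\{j\}$ or $J=\{j,k\}$, the derivative $N_J$ is the density of $Z_J$ at $t_J$ times $\P(Z\leq t\mid Z_J=t_J)$. For $J=\{j\}$, the second factor is constant in the direction $\Sigma e_j$. This gives the first three claims.

Let $E_J$ be the set of points $x+\Sigma\alpha$ with $x\leq t$, $x_J=t_J$, $\alpha_J>0$ and $\alpha_{J^c}=0$. Here $x$ is the projection of $x+\Sigma\alpha$ onto $\{x:x\leq t\}$ in the inner product given by $\Sigma^{-1}$. So the point determines $x$ and $\alpha$, and the sets $E_J$ are disjoint from each other and from the orthant. Regressing $Z$ on $Z_J$ shows that, on $\{Z\in E_J\}$, the vector $\alpha_J$ has sub-probability density
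\[
 N_J\det(\Sigma_{JJ})\exp(-\alpha't-\alpha'\Sigma\alpha/2).
\]

The part of $E_{\{j\}}$ with $\alpha_j\leq1/(1+|t_j|)$ has probability at least $cN_j/(1+|t_j|)$. On it, $1+|t_j|\leq2+\|Z\|_\infty$. Summing over $j$ gives $\sum_jN_j\leq C(2+\g)\leq C\g$.

For \eqref{eq:ridge}, write $\Sigma_{jk}=\cos\vartheta$ with $0<\vartheta<\pi$. The weight of $N_{jk}$ equals $\sin\vartheta\sqrt{1-\cos\vartheta}$, which is at most $\vartheta\sin\vartheta$. If $t_J'\Sigma_{JJ}^{-1}t_J>16L$, the term indexed by $J$ is at most $Ce^{-7L}$, by the formula for the density of $Z_J$. There are at most $e^{2L}$ such terms.

For the other $J$, restrict $E_J$ to $\alpha'\Sigma\alpha\leq1/L$. There $|\alpha't|\leq4$ and $Z\leq t+L^{-1/2}\one$. The admissible $\alpha_J$ have Lebesgue measure $L^{-1/2}$ if $|J|=1$, and $\vartheta/(2L\sin\vartheta)$ if $|J|=2$. The restricted sets thus have probability at least $c|t_j|N_j/L$ and $c\vartheta\sin\vartheta\,N_{jk}/L$, respectively. Summing over $J$ proves \eqref{eq:ridge}.
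\end{proof}

In particular,
\begin{equation}\label{eq:anti}
 \P(Z\leq z+w\one)-\P(Z\leq z)\leq C\g w\qquad(w\geq0).
\end{equation}

Let $K\geq9$ and $L\geq\log(e^2d)$ be parameters. The constants $c,C$ do not depend on $K$ until it is fixed at the end of a proof. Put
\[
 \beta=K^2\delta,\qquad\ell=\beta L,\qquad S(x)=\beta\log\sum_je^{x_j/\beta},\qquad f(x)=\varphi\big(S(x)/\ell\big),
\]
where $\varphi(u)=1/(1+e^{-u})$. The function $u\mapsto1/(1+u^{1/L})$ is completely monotone, so it equals $\E e^{-Ru}$ for a positive random variable $R$. Take $u=\sum_je^{x_j/\beta}$, and let $\Upsilon_j=\beta\log(R/E_j)$ with independent standard exponentials $E_j$. Then
\begin{equation}\label{eq:mix}
 f(x)=1-\P(x+\Upsilon\leq0).
\end{equation}
Hence $\dist_f(V,V'):=\sup_z|\E f(V-z)-\E f(V'-z)|\leq\dist(V,V')$.

\begin{lemma}\label{lem:smooth}
Let $V$ be a random vector, and let $\zeta$ be independent of $V$ and $Z$ with $\P(\|\zeta\|_\infty\leq r)\geq3/4$. Then
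\[
 \dist(V,Z)\leq2\dist(V+\zeta,Z+\zeta)+C\g r\qquad\text{and}\qquad\dist(V,Z)\leq2\dist_f(V,Z)+C\g\ell .
\]
The same holds with $Z$ replaced by $\sigma Z$ for any $\sigma\geq1$.
\end{lemma}
\begin{proof}
Let $D(z)=\P(V\leq z)-\P(Z\leq z)$. If $\|u\|_\infty\leq r$, then \eqref{eq:anti} gives
\[
 D(z+r\one-u)\geq D(z)-C\g r\qquad\text{and}\qquad D(z-r\one-u)\leq D(z)+C\g r .
\]
Averaging over $u=\zeta$ yields $\dist(V+\zeta,Z+\zeta)\geq\frac34(|D(z)|-C\g r)-\frac14\dist(V,Z)$, and the first claim follows.

Now let $\zeta$ be $\ell\one$ times a standard logistic variable. Since $\max_jx_j\leq S(x)\leq\max_jx_j+\ell$, the probability $1-\P(V+\zeta\leq z)$ lies between $\E f(V-z-\ell\one)$ and $\E f(V-z)$. So $\dist(V+\zeta,Z+\zeta)\leq\dist_f(V,Z)+C\g\ell$, and the first claim implies the second.
\end{proof}

\subsection{Two quadratic forms}
Put $\pi_j=e^{(x_j-S)/\beta}$, so that $\pi$ is a probability vector and $f_j=\ell^{-1}\varphi'(S/\ell)\pi_j$. With $T=\tanh(S/(2\ell))$,
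\begin{align}
 D\log f_j[v]&=\frac{v_j-\pi'v}\beta-\frac{T\,\pi'v}\ell,\label{eq:dlog}\\
 \Theta[v]:=-D^2\log f_j[v,v]&=\Big(\frac1\beta+\frac T\ell\Big)\frac{\Var_\pi(v)}\beta+\frac{2\varphi'(S/\ell)}{\ell^2}(\pi'v)^2.\notag
\end{align}
Because $\ell\geq2\beta$, the form $\Theta[v]$ is within absolute factors of
\[
 \beta^{-2}\sum_{j,k}\pi_j\pi_k(v_j-v_k)^2+\ell^{-2}\varphi'(S/\ell)\sum_j\pi_jv_j^2 .
\]
It follows that $0\leq\Theta[v]\leq C\beta^{-2}\sum_j\pi_jv_j^2$. It also follows that $f_j$ and $\Theta[v]$ change by at most an absolute factor when $x$ moves by at most $\beta$ in the maximum norm.

For $s>0$, let $F(y)=\E f(y+\sqrt sZ)$, $\psi_j=F_j>0$ and $\Psi=\sum_j\psi_j$. At a point $y$, define
\[
 \langle v,w\rangle_\psi=\sum_j\psi_jv_jw_j,\qquad A_{jk}=\partial_k\log\psi_j,\qquad M_j=-\nabla^2\log\psi_j,
\]
and
\[
 \mc I_y[v]=\|Av\|_\psi^2,\qquad\mc J_y[v]=\sum_j\psi_jM_j[v],\qquad\mc Q_y=\mc I_y+\mc J_y .
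\]
Then $D^2F[v,w]=\langle v,Aw\rangle_\psi$ and $D^2\Psi=\mc I-\mc J$.

\begin{lemma}\label{lem:forms}
\begin{enumerate}
\item[(a)] The matrix $A$ is self-adjoint for $\langle\cdot,\cdot\rangle_\psi$. Its operator norm is at most $3/\beta$ for both $\|\cdot\|_\infty$ and $\|\cdot\|_\psi$. Also $\|A\one\|_\infty\leq1/\ell$.
\item[(b)] Each $M_j$ is positive semidefinite, and $\mc Q_y[v]\leq C\beta^{-2}\|v\|_\psi^2$.
\item[(c)] If $\|\tilde y-y\|_\infty\leq\beta$, then $\mc J_{\tilde y}\leq C\mc J_y$ and $\mc I_{\tilde y}\leq C\mc I_y+C\beta^{-2}\|\tilde y-y\|_\infty^2\,\mc J_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bounds in the maximum norm follow by averaging \eqref{eq:dlog}. Self-adjointness is the symmetry of $\nabla^2F$. The norm for $\|\cdot\|_\psi$ is therefore the spectral radius, which is at most $3/\beta$.

For the rest we use a variational formula of the kind introduced by \citet{BBN03}. \citet{LM26} use a related formula for the same curvature. Let $G=\sqrt s\,\Sigma^{1/2}$, and let $\nu$ be the probability measure with density proportional to $f_j(y+Gz)e^{-|z|^2/2}$. Evaluating $\Theta$ and $f_j$ at $y+Gz$, we have
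\[
 M_j[v]=\E_\nu\Theta[v]-\Var_\nu(\eta),\qquad\eta=D\log f_j[v].
\]
Let $\mc L$ be the Laplacian with the drift that makes it symmetric in $L^2(\nu)$. The functions $\mc Lu$ with $u\in C_c^\infty$ are dense in the mean-zero subspace of $L^2(\nu)$ \citep{CFM04}. Hence $\Var_\nu(\eta)=\sup_u\{2\E_\nu\eta\mc Lu-\E_\nu(\mc Lu)^2\}$. Integration by parts and Bochner's identity give
\[
 \E_\nu\eta\mc Lu=\E_\nu\Theta[v,G\nabla u],\qquad\E_\nu(\mc Lu)^2=\E_\nu\big(\Theta[G\nabla u]+|\nabla u|^2+\|\nabla^2u\|_{\mathrm{HS}}^2\big).
\]
Thus
\begin{equation}\label{eq:var}
 M_j[v]=\inf_{u\in C_c^\infty}\E_\nu\big(\Theta[v-G\nabla u]+|\nabla u|^2+\|\nabla^2u\|_{\mathrm{HS}}^2\big)\geq0 .
\end{equation}

The choice $u=0$ gives $M_j[v]\leq C\beta^{-2}\|v\|_\infty^2$. Together with $\sum_jf_j\pi_k=f_k$, it also gives $\mc J[v]\leq C\beta^{-2}\|v\|_\psi^2$. With (a), this proves (b).

When $y$ moves by at most $\beta$, the density of $\nu$ and the form $\Theta$ change by absolute factors. All terms in \eqref{eq:var} are nonnegative, so $M_j(\tilde y)\preceq CM_j(y)$. Also $\psi_j(\tilde y)\leq C\psi_j(y)$. This proves the claim on $\mc J$. Finally, with $w=\tilde y-y$,
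\[
 \big(A(\tilde y)v-A(y)v\big)_j^2=\Big(\int_0^1M_j(y+uw)[v,w]\,du\Big)^2\leq C\beta^{-2}\|w\|_\infty^2\,M_j(y)[v]
\]
by the Cauchy--Schwarz inequality for $M_j$. This proves the claim on $\mc I$.
\end{proof}

\subsection{The modified test function}
Let $h\in\{K\delta,-K\delta\}$, and let $\kappa$ be a constant with $\psi_j\leq\kappa$ for all $j$ and $d\kappa\leq e^L$. For $x\in\R^d$, the map
\[
 y\mapsto\mathsf T(y):=\big(x_j+h\log(\kappa/\psi_j(y))\big)_{j\leq d}
\]
has Lipschitz constant at most $3/K\leq1/3$ in the maximum norm. It therefore has a unique fixed point $y(x)$. By the implicit function theorem, $y(x)$ is smooth in $(x,s)$ and has Jacobian
\[
 \mathsf R=(I_d+hA)^{-1},\qquad\|\mathsf R-I_d\|\leq1/2,
\]
where the bound holds for both operator norms in Lemma~\ref{lem:forms}(a). Define
\[
 U(x)=F(y(x))+h\Psi(y(x)).
\]

\begin{lemma}\label{lem:U}
Write $y=y(x)$, and evaluate $F$, $\Psi$ and their derivatives at $y$ unless another argument is shown.
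\begin{enumerate}
\item[(a)] $\nabla U(x)=\psi$ and $\partial_sU(x)=\frac12\sum_{j,k}\Sigma_{jk}F_{jk}$.
\item[(b)] Both $F(y)$ and $U(x)$ lie between $F(x)$ and $F(x+hL\one)+h$.
\item[(c)] $\sgn(h)\big(D^2F[v,v]-D^2U(x)[v,v]\big)\geq\frac12K\delta\,\mc I_y[v]$.
\item[(d)] $|D^3U(x)[v,v,w]|\leq C\|w\|_\infty\mc Q_y[v]$.
\item[(e)] $\big|D^2\Psi[v,\mathsf Rv]-\mc I_y[v]+\mc J_y[v]\big|\leq CK^{-1}\mc Q_y[v]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function
\[
 H(\tilde y)=F(\tilde y)+h\kappa\sum_je^{(x_j-\tilde y_j)/h}
\]
has a critical point at $y$, with value $U(x)$. Differentiating this value in $x$ and $s$, and using the heat equation for $F$, gives (a).

From any starting point, the flow with velocity $u=\mathsf T(\tilde y)-\tilde y$ converges to $y$, since $\mathsf T$ is a contraction. Along the flow, $H$ has derivative $\sum_j\psi_j(\tilde y)(1-e^{u_j/h})u_j$, which has the sign of $-h$. So $y$ is a global minimizer of $H$ if $h>0$, and a global maximizer if $h<0$. If $h>0$, then $y\geq x$ because $\psi_j\leq\kappa$, and therefore
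\[
 F(x)\leq F(y)\leq U(x)\leq H(x+hL\one)\leq F(x+hL\one)+h .
\]
If $h<0$, all inequalities are reversed. This is (b).

By (a), $D^2U[v,v]=\langle v,A\mathsf Rv\rangle_\psi$. Since $A-A\mathsf R=hA\mathsf RA$, we get
\[
 D^2F[v,v]-D^2U[v,v]=h\langle Av,\mathsf RAv\rangle_\psi,
\]
which gives (c).

Put $b=A\mathsf Rv$, so that $\mathsf Rv=v-hb$ and $\|b\|_\psi^2\leq4\mc I_y[v]$. Lemma~\ref{lem:forms}(b) gives
\begin{equation}\label{eq:hb}
 \mc Q_y[hb]\leq CK^{-2}\mc I_y[v],\qquad\text{and hence}\qquad\mc Q_y[\mathsf Rv]\leq C\mc Q_y[v].
\end{equation}
Let $\mathsf m$ be the vector with entries $M_j[\mathsf Rv]\geq0$. Differentiating the fixed point equation twice gives $D^2y[v,v]=h\mathsf R\mathsf m$. Since $\log U_j=\log\kappa+(x_j-y_j)/h$, it follows that $D\log U_j[v]=b_j$ and $D^2\log U_j[v,v]=-(\mathsf R\mathsf m)_j$. Therefore
\[
 D^3U[v,v,w]=\sum_j\psi_jw_jb_j^2-\langle\mathsf Rw,\mathsf m\rangle_\psi .
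\]
In absolute value this is at most $2\|w\|_\infty\mc Q_y[\mathsf Rv]$, and \eqref{eq:hb} gives (d).

Finally, $D^2\Psi=\mc I-\mc J$ with both forms nonnegative. So $|D^2\Psi[v,hb]|^2\leq\mc Q_y[v]\,\mc Q_y[hb]$, and (e) follows from \eqref{eq:hb}.
\end{proof}

\subsection{Sums with a Gaussian component}
\begin{proposition}\label{prop:main}
For $0<a<1$,
\[
 \dist\big(\sqrt{1-a}\,W+\sqrt a\,Z,\ Z\big)\leq C\delta\g\log(d/a).
\]
\end{proposition}
\begin{proof}
Take $L=\log(e^2d/a)$ and $\kappa=a^{-1/2}$. We may assume that $\delta L\leq1$, as the bound is trivial otherwise. Put $W_s=\sqrt{1-s}\,W+\sqrt sZ$ and $\rho=\dist(W_a,Z)$. For $s\geq a$, the vector $W_s$ is distributed as a multiple of $W_a$ plus independent Gaussian noise. Conditioning on the noise shows that $\dist(W_s,Z)\leq\rho$.

By \eqref{eq:mix},
\begin{equation}\label{eq:FN}
 F(y)=1-\E N(t),\qquad t=-(y+\Upsilon)/\sqrt s .
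\end{equation}
So Lemma~\ref{lem:gauss} gives $\psi_j\leq\kappa$ and $\Psi\leq C\g/\sqrt s$ for $s\in[a,1]$. In particular, Lemma~\ref{lem:U} applies. Fix $z\in\R^d$ and the sign of $h$, and set
\[
 X=\sqrt{1-s}\,W-z,\qquad Y=y(X),\qquad\mathfrak u(s)=\E U(X).
\]

\medskip\noindent\textbf{Step 1: Differentiation.}
Let $\tilde\xi_i$ be independent copies of the $\xi_i$, and put $X_{i,u}=X+\sqrt{1-s}\,(u\tilde\xi_i-\xi_i)$ for $u\in[0,1]$. The pair $(\tilde\xi_i,X_{i,1})$ is distributed as $(\xi_i,X)$, and $\tilde\xi_i$ is centered and independent of $X_{i,0}$. Hence every smooth vector field $\chi$ satisfies
\begin{equation}\label{eq:stein}
 \frac{\E\,W'\chi(X)}{\sqrt{1-s}}=\sum_i\int_0^1\E\,\tilde\xi_i'\,D\chi(X_{i,u})\,\tilde\xi_i\,du .
\end{equation}
Taking $\chi=\nabla U$ and using Lemma~\ref{lem:U}(a), we obtain for $a\leq s<1$
\[
 2\mathfrak u'(s)=\sum_i\int_0^1\E\big(D^2F(Y)-D^2U(X_{i,u})\big)[\tilde\xi_i]\,du .
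\]
On the segment from $X$ to $X_{i,u}$, the point $y(\cdot)$ stays within $4\delta$ of $Y$ in the maximum norm. Put $\bar{\mc I}=\sum_i\E\mc I_Y[\tilde\xi_i]$ and $\bar{\mc J}=\sum_i\E\mc J_Y[\tilde\xi_i]$. Lemma~\ref{lem:U}(c),(d) and Lemma~\ref{lem:forms}(c) give
\begin{equation}\label{eq:gain}
 2\sgn(h)\mathfrak u'(s)\geq\tfrac12K\delta\bar{\mc I}-C\delta(\bar{\mc I}+\bar{\mc J}).
\end{equation}

\medskip\noindent\textbf{Step 2: Replacing $\bar{\mc J}$ by $\bar{\mc I}$.}
Apply \eqref{eq:stein} to $\chi(x)=(\nabla\Psi)(y(x))$. The integrand is then $D^2\Psi[\tilde\xi_i,\mathsf R\tilde\xi_i]$ at the point $y(X_{i,u})$. For large $K$, Lemma~\ref{lem:U}(e) bounds it above by $(2\mc I-\frac12\mc J)[\tilde\xi_i]$ at that point. Lemma~\ref{lem:forms}(c) moves the point to $Y$ and gives
\[
 (1-s)^{-1/2}\,\E D\Psi(Y)[W]\leq C\bar{\mc I}+CK^{-4}\bar{\mc J}-c\bar{\mc J}.
\]
For large $K$, therefore, $\bar{\mc J}\leq C\bar{\mc I}+C(1-s)^{-1/2}\E|D\Psi(Y)[W]|$. Insert this in \eqref{eq:gain}. Once $K$ exceeds an absolute constant, the total coefficient of $\bar{\mc I}$ is nonnegative, and so
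\begin{equation}\label{eq:deriv}
 \sgn(h)\mathfrak u'(s)\geq-C\delta(1-s)^{-1/2}\,\E|D\Psi(Y)[W]| .
\end{equation}

\medskip\noindent\textbf{Step 3: A pointwise bound.}
Let $\Xi$ be the smallest number such that
\[
 |W_j|\leq\Xi\qquad\text{and}\qquad|W_j+W_k|\leq\Xi\big(\sqrt{1+\Sigma_{jk}}+\delta\sqrt L\big)\qquad\text{for all }j\neq k .
\]
Put $w=\max\{\ell,\sqrt{s/L}\}$. We claim that, for all $y$,
\begin{equation}\label{eq:point}
 |D\Psi(y)[W]|\leq C\Xi\Big(\frac{F(y)-F(y-w\one)}{w^2}+\frac\g{\sqrt{sL}}\Big).
\end{equation}

Suppose first that $w=\ell$. We have $|D\Psi[W]|=|\langle A\one,W\rangle_\psi|\leq\Xi\Psi/\ell$. Since $|D\log\Psi[\one]|\leq1/\ell$, we also have $F(y)-F(y-\ell\one)\geq\ell\Psi/e$. This gives \eqref{eq:point}.

Now let $w=\sqrt{s/L}$. By \eqref{eq:FN} and the identity in Lemma~\ref{lem:gauss}, every $v\in\R^d$ satisfies
\[
 D\Psi(y)[v]=\frac1s\,\E_\Upsilon\Big[\sum_jv_jt_jN_j-\sum_{j<k}(v_j+v_k)(1-\Sigma_{jk})N_{jk}\Big].
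\]
Let $\Omega$ be $1/s$ times the $\Upsilon$-expectation of the left side of \eqref{eq:ridge}. As $1/s\leq e^L$,
\[
 \Omega\leq Cw^{-2}[F(y)-F(y-w\one)]+Ce^{-4L}.
\]
The choice $v=\one$ gives $s^{-1}\E_\Upsilon\sum_{j<k}(1-\Sigma_{jk})N_{jk}\leq\Omega+\Psi/\ell$. The choice $v=W$ then gives
\[
 |D\Psi[W]|\leq\Xi\big(\Omega+\delta\sqrt L\,(\Omega+\Psi/\ell)\big)\leq\Xi\big(2\Omega+\Psi/\sqrt L\big).
\]
Since $\Psi\leq C\g/\sqrt s$, this proves \eqref{eq:point}.

\medskip\noindent\textbf{Step 4: Taking expectations.}
Because $\mathsf R\one\geq\one/2$, we have $y(X-2w\one)\leq Y-w\one$. Lemma~\ref{lem:U}(b) and $|h|L\leq w$ now give
\[
 F(Y)-F(Y-w\one)\leq F(X+w\one)-F(X-3w\one)+2|h| .
\]
By \eqref{eq:anti}, \eqref{eq:mix} and $\dist(W_s,Z)\leq\rho$, the right side has expectation at most $C\g w+2\rho$.

Bernstein's inequality and a union bound give $\P(\Xi>Cu\sqrt L)\leq Cd^2e^{-uL}$ for $u\geq1$. So $\E(\Xi-C_0\sqrt L)_+\leq Ce^{-2L}$ for an absolute constant $C_0$. Note that $0\leq F\leq1$ and $w^{-2}\leq Le^L$. Hence \eqref{eq:point} implies
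\[
 \E|D\Psi(Y)[W]|\leq C\sqrt L\Big(\frac\g w+\frac\rho{w^2}\Big)+\frac{C\g}{\sqrt s}\leq\frac{CL}{\sqrt s}\Big(\g+\frac\rho\ell\Big).
\]
The last step uses $w\geq\sqrt{s/L}$ and $w^2\geq\ell\sqrt{s/L}$.

\medskip\noindent\textbf{Step 5: Conclusion.}
The function $(s(1-s))^{-1/2}$ is integrable on $(0,1)$, and $\delta L/\ell=K^{-2}$. Integrating \eqref{eq:deriv} therefore gives
\[
 \sgn(h)\big(\mathfrak u(a)-\mathfrak u(1)\big)\leq C\delta\g L+CK^{-2}\rho .
\]
By Lemma~\ref{lem:U}(b) and \eqref{eq:anti},
\[
 \sgn(h)\big(\E f(W_a-z)-\mathfrak u(a)\big)\leq0,\qquad\sgn(h)\big(\mathfrak u(1)-\E f(Z-z)\big)\leq C\g\ell .
\]
Using both signs of $h$, we conclude that $\dist_f(W_a,Z)\leq C\g\ell+CK^{-2}\rho$. By Lemma~\ref{lem:smooth}, $\rho$ obeys a bound of the same form. Fixing $K$ large enough gives $\rho\leq C\delta\g L$.
\end{proof}

\subsection{Creating the Gaussian component}
\begin{proof}[Proof of Theorem~\ref{thm:clt}]
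Now take $L=\log(e^2d)$, let $K$ be a free parameter again, and assume that $\delta L\leq1$. Put $s_0=\delta^2L$ and $\tau_1=d^{-12}$. For $\tau\in[0,\tau_1]$, consider the dropout path of \citet{AL26},
\[
 \eta_i=(1+\tau)B_i\xi_i,\qquad V_\tau=\sum_i\eta_i,
\]
where the $B_i$ are independent Bernoulli variables with mean $p=(1-\tau)/(1+\tau)^2$. The covariance of $V_\tau$ is $(1-\tau)\Sigma$. With $s=\tau+s_0$, define
\[
 \widetilde W_\tau=V_\tau+\sqrt sZ,\qquad\widetilde Z=\sqrt{1+s_0}\,Z,\qquad\rho=\sup_{0\leq\tau\leq\tau_1}\dist(\widetilde W_\tau,\widetilde Z).
\]
Apply Proposition~\ref{prop:main} to the summands $\eta_i/\sqrt{1-\tau_1}$ with $a=(\tau_1+s_0)/(1+s_0)\geq\tau_1$. It gives
\begin{equation}\label{eq:endpoint}
 \dist(\widetilde W_{\tau_1},\widetilde Z)\leq C\delta\g L .
\end{equation}
Fix $z$, and put $X=V_\tau-z$ and $\mathfrak p(\tau)=\E F(X)=\E f(\widetilde W_\tau-z)$.

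\medskip\noindent\textbf{Step 1: Differentiation.}
Write $G^*(x)=\sup_{\|u\|_\infty\leq4\delta}|G(x+u)|$. For a smooth function $G$,
\[
 \frac d{d\tau}\E G(x+\eta_i)=\frac{dp}{d\tau}\,\E\big[G(x+(1+\tau)\xi_i)-G(x)\big]+p\,\E DG(x+(1+\tau)\xi_i)[\xi_i].
\]
We have $p(1+\tau)^2=1-\tau$ and $p(1+\tau)^3=1-\tau^2$. By Taylor expansion, the right side therefore equals
\[
 -\tfrac12\E D^2G(x)[\xi_i,\xi_i]-\tfrac\tau3\E D^3G(x)[\xi_i,\xi_i,\xi_i]
\]
plus a fourth-order remainder. We use this with $G=F$ and $x=X-\eta_i$.

The dependence of $F$ on $s$ adds $\frac12\sum_i\E D^2F(X)[\tilde\xi_i,\tilde\xi_i]$ to $\mathfrak p'$, where the $\tilde\xi_i$ are independent copies of the $\xi_i$. Expand this term around $X-\eta_i$. As $\eta_i$ is centered, it cancels the second-order terms above up to another fourth-order remainder.

All remaining derivatives are evaluated within $2\delta$ of $X-\eta_i$. Adding a fresh copy of $\eta_i$ to $X-\eta_i$ restores the distribution of $X$. We may thus take $X$ independent of $(\xi_i,\tilde\xi_i)$ in the resulting bound,
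\begin{equation}\label{eq:pprime}
 |\mathfrak p'(\tau)|\leq C\tau\sum_i\E\big(D^3F[\xi_i,\xi_i,\xi_i]\big)^*(X)+C\sum_i\sum_{v\in\{\xi_i,\tilde\xi_i\}}\E\big(D^4F[v,v,\xi_i,\xi_i]\big)^*(X).
\end{equation}

\medskip\noindent\textbf{Step 2: Two crude estimates.}
Let $|v|_\Sigma^2=v'\Sigma^{-1}v$ and $\sigma_j=\Sigma e_j$. Then $|\sigma_j|_\Sigma=1$, $|v_j|\leq|v|_\Sigma$ and $\sum_i\E|\xi_i|_\Sigma^2=\E|Z|_\Sigma^2=d$. For bounded $G$, Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
 \big|D^2\{\E G(\cdot+\sqrt sZ)\}(x)[v,w]\big|\leq s^{-1}|v|_\Sigma|w|_\Sigma\,\E\big[(1+|Z|_\Sigma^2)\,|G(x+\sqrt sZ)|\big].
\end{equation}
Next, put $\theta_{jk}=(1-\Sigma_{jk}^2)^{1/2}$. We claim that, for all $x\in\R^d$, $j\neq k$ and $\|w\|_\infty\leq\beta$,
\begin{equation}\label{eq:crude}
 \E f_j^*(X+x)\leq C,\qquad\E f_{jk}^*(X+x)+\E\big(D^2f_{jk}[w,w]\big)^*(X+x)\leq CL^2/\theta_{jk}.
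\end{equation}
Indeed, \eqref{eq:dlog} gives $f_{jk}=-\ell^{-1}\varphi'(S/\ell)\pi_j\pi_k(1/\beta+T/\ell)$. Also $\varphi'(u)\leq e^{-|u|}$ and $|x_j|\leq|S|+(S-x_j)$. Hence
\[
 f_j^*(x)\leq C\ell^{-1}e^{-|x_j|/\ell},\qquad f_{jk}^*(x)+\big(D^2f_{jk}[w,w]\big)^*(x)\leq C\beta^{-2}e^{-(|x_j|+|x_k|)/(2\ell)}.
\]
The function $e^{-|u|/2}$ is dominated by a multiple of its convolution with the Fej\'er kernel. That convolution has a bounded Fourier transform supported in $[-1,1]$. If $u\in\R^d$ is supported on $\{j,k\}$ and $\|u\|_\infty\leq1/\ell$, then $|u'\eta_i|\leq1/2$. The characteristic function of $X$ at such $u$ therefore has modulus at most $e^{-cu'\Sigma u}$. By Fourier inversion, the two exponentials above have expectations at most $C\ell$ and $C\ell^2/\theta_{jk}$ at $X+x$. This proves \eqref{eq:crude}.

Since $D^3F[v,v,v]=\sum_jv_jD^2\psi_j[v,v]$, the bounds \eqref{eq:ibp} and \eqref{eq:crude} show that the cubic part of \eqref{eq:pprime} is at most $C\tau\delta d^3/s\leq C\delta d^3$.

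\medskip\noindent\textbf{Step 3: The quartic terms.}
Put $c_{jk}(v)=2v_jv_k-\Sigma_{jk}(v_j^2+v_k^2)$. Then
\[
 D^2F[v,v]=\sum_jv_j^2D\psi_j[\sigma_j]+\sum_{j<k}c_{jk}(v)F_{jk}.
\]
Differentiate twice in a direction $w$, and use that $w-w_j\sigma_j$ has vanishing $j$th coordinate. This gives
\begin{align*}
 D^4F[v,v,w,w]={}&\sum_jv_j^2w_j^2\,D^3\psi_j[\sigma_j,\sigma_j,\sigma_j]\\
 &+\sum_j\sum_{k\neq j}v_j^2(w_k-\Sigma_{jk}w_j)\,D^2F_{jk}[\sigma_j,w+w_j\sigma_j]\\
 &+\sum_{j<k}c_{jk}(v)\,D^2F_{jk}[w,w].
\end{align*}
We bound the contributions of these three sums to \eqref{eq:pprime}, where $w=\xi_i$.

\emph{Third sum.} Let $\epsilon\in\{-1,1\}$ satisfy $\epsilon\Sigma_{jk}\geq0$. Then
\[
 |c_{jk}(v)|\leq(v_j-\epsilon v_k)^2+(1-|\Sigma_{jk}|)(v_j^2+v_k^2),
\]
and so $\sum_i\E|c_{jk}(\xi_i)|\leq4\theta_{jk}^2$. By \eqref{eq:crude}, the pair $(j,k)$ contributes at most $CL^2\theta_{jk}$. On the other hand, $|c_{jk}(v)|\leq4\delta^2$, so by \eqref{eq:ibp} and \eqref{eq:crude} it contributes at most $C\delta^2d^2L^2/(s\theta_{jk})$. Taking the geometric mean and summing over pairs gives $C\delta d^3L^2/\sqrt s$.

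\emph{Second sum.} The Cauchy--Schwarz inequality gives $\sum_i\E|\xi_{i,k}-\Sigma_{jk}\xi_{i,j}|\,|\xi_i|_\Sigma\leq\theta_{jk}\sqrt d$. By \eqref{eq:ibp} and \eqref{eq:crude}, the contribution is at most $C\delta^2d^4L^2/s$. This is at most $C\delta d^4L^2/\sqrt s$, because $s\geq\delta^2$.

\emph{First sum.} We have $\sum_i\E v_j^2w_j^2\leq\delta^2$, $f_j^*\leq Cf_j$ and
\[
 D^3\psi_j(x)[\sigma_j,\sigma_j,\sigma_j]=s^{-3/2}\,\E\big[(Z_j^3-3Z_j)f_j(x+\sqrt sZ)\big].
\]
Split the expectation according to whether $|Z_j|\leq3\sqrt L$, and use \eqref{eq:crude} on the tail. The contribution is then at most
\[
 C\delta^2s^{-3/2}\Big(L^{3/2}\,\E\sum_jf_j(\widetilde W_\tau-z)+1\Big)\leq C\delta^2s^{-3/2}L^{3/2}\Big(\g+\frac\rho\ell\Big).
\]
For the last inequality we used $\sum_jf_j(x)\leq e\ell^{-1}[f(x)-f(x-\ell\one)]$, together with \eqref{eq:anti} and \eqref{eq:mix}.

\medskip\noindent\textbf{Step 4: Conclusion.}
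We have shown that
\[
 |\mathfrak p'(\tau)|\leq C\delta d^4L^2s^{-1/2}+C\delta^2L^{3/2}s^{-3/2}(\g+\rho/\ell).
\]
Since $\tau_1=d^{-12}$ and $s_0=\delta^2L$, the integral of this bound over $[0,\tau_1]$ is at most $C\delta\g L+CK^{-2}\rho$. With \eqref{eq:endpoint} and Lemma~\ref{lem:smooth}, it follows that $\rho\leq C\g\ell+CK^{-2}\rho$. Fixing $K$ large gives $\rho\leq C\delta\g L$.

Finally, $V_0=W$. Apply Lemma~\ref{lem:smooth} with $\zeta\sim\gamma_{s_0\Sigma}$ and $r=4\g\sqrt{s_0}$, which is admissible by Markov's inequality. As $\g\leq C\sqrt L$, we obtain
\[
 \dist(W,Z)\leq2\rho+C\g^2\delta\sqrt L\leq C\delta\g L.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm:clip} and~\ref{thm:wins}}\label{app:upper}
We use two standard facts about a covariance matrix $A$ whose diagonal is bounded below by a positive constant. The constants $C$ in them depend only on that lower bound.
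\begin{itemize}
\item Moving the endpoints of $H\in\mc H_d$ by at most $w$ changes $\gamma_A(H)$ by at most $Cw\sqrt{\log(d)}$. This is Nazarov's inequality; see Lemma~A.1 of \citet{CCK17}.
\item For any covariance matrix $A'$, we have $\sup_{H\in\mc H_d}|\gamma_A(H)-\gamma_{A'}(H)|\leq C\log(d)\max_{j,k}|A_{jk}-A'_{jk}|^{1/2}$. This is Proposition~2.1 of \citet{CCKK22}, applied to $(Z,-Z)$.
\end{itemize}

Let $P\in\mc P_d^0$, $b>0$ and $u\in\{\log(d),\log(dn)\}$. Put
\[
 B=b(n/u)^{1/m},\qquad r=u(u/n)^{1/2-1/m},\qquad X_{i,j}^\circ=\phi_{-B,B}(X_{i,j}).
\]
Let $S^\circ=n^{-1/2}\sum_iX_i^\circ$, and let $v_j^\circ$ be the empirical variance of the values $X_{i,j}^\circ$, $i\leq n$.

\begin{lemma}\label{lem:clip}
Suppose that a random vector $T$ and random variables $\hat\sigma_j\geq0$ satisfy, with probability at least $1-1/n$,
\begin{equation}\label{eq:close}
 \|T-S^\circ\|_\infty\leq C_0Bu/\sqrt n\qquad\text{and}\qquad\max_j|\hat\sigma_j^2-v_j^\circ|\leq C_0B^2u/n .
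\end{equation}
Then $\rho_n(T,\Sigma)\vee\rho_n\big((T_j/\hat\sigma_j)_{j\leq d},\Sigma_0\big)\leq Cr$, where $C$ depends only on $b,b_1,b_2,m$ and $C_0$.
\end{lemma}
\begin{proof}
We may assume that $r$ is small. Then $u/n$ is small and $B$ is large. Each of $Bu^{3/2}/\sqrt n$, $\sqrt{nu}\,B^{1-m}$ and $uB^{1-m/2}$ is a constant multiple of $r$, and $1/n\leq Cr$.

We have $|X_{1,j}-X_{1,j}^\circ|\leq\min\{B^{1-m}|X_{1,j}|^m,\ B^{2-m}|X_{1,j}|^{m-1}\}$. By H\"older's inequality, the mean and the covariance matrix $\Sigma^\circ$ of $X_1^\circ$ satisfy
\[
 \|\E X_1^\circ\|_\infty\leq CB^{1-m},\qquad\max_{j,k}|\Sigma_{jk}^\circ-\Sigma_{jk}|\leq CB^{2-m}.
\]
In particular $\Sigma_{jj}^\circ\geq b_1^2/2$. After standardizing the coordinates, Theorem~\ref{thm:clt} applies with $\delta=CB/\sqrt n$ and gives $\rho_n(S^\circ-\E S^\circ,\Sigma^\circ)\leq Cr$. By the two facts above, we may replace $\Sigma^\circ$ by $\Sigma$, remove the centering and pass from $S^\circ$ to $T$, each at cost $Cr$. Thus $\rho_n(T,\Sigma)\leq Cr$.

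Let $\bar u=\log(dn)$. By the bound just proved, $\|T\|_\infty\leq C\sqrt{\bar u}$ outside an event of probability $Cr$. Next, $\E(X_{1,j}^\circ)^4\leq CB^{(4-m)_+}$ and $B^{2-m}\leq CB^2\bar u/n$. Apply Bernstein's inequality to the first two empirical moments of the $X_{i,j}^\circ$, and use \eqref{eq:close}. With probability at least $1-C/n$,
\[
 \max_j|\hat\sigma_j^2-\Sigma_{jj}|\leq C\epsilon,\qquad\epsilon:=B^{(4-m)_+/2}\sqrt{\bar u/n}+B^2\bar u/n .
\]
Moreover,
\[
 \frac{\epsilon\sqrt{\bar uu}}r\leq C\,\frac{\bar u}u\Big(B^{(4-m)_+/2-1}+B\sqrt{\bar u/n}\Big)\leq C .
\]
The last inequality is immediate if $\bar u\leq2u$. Otherwise $\bar u\leq2\log(n)$, and the bracket is bounded by a constant times a negative power of $n$ because $m>2$.

In particular $\epsilon$ is small. Outside an event of probability $Cr$, we conclude that
\[
 \max_j\big|T_j/\hat\sigma_j-T_j/\Sigma_{jj}^{1/2}\big|\leq C\epsilon\sqrt{\bar u}\leq Cr/\sqrt u .
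\]
The vector $(T_j/\Sigma_{jj}^{1/2})_{j\leq d}$ has error at most $Cr$ for the target $\gamma_{\Sigma_0}$. Nazarov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clip}]
Apply Lemma~\ref{lem:clip} with $b=1$, $u=\log(d)$, $T=S^\circ$ and $\hat\sigma_j^2=v_j^\circ$. Combining the result with Theorem~\ref{thm:lower} gives \eqref{eq:minimax}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wins}]
By translation equivariance we may assume that $\mu=0$. Take $u=\log(dn)$ and $\lambda_0=\lambda\wedge\lambda'$. The number $N_j$ of indices $i$ with $|X_{i,j}|>B$ is binomial with mean at most $(b_2/b)^mu$. If $b$ is large enough in terms of $b_2,m$ and $\lambda_0$, Chernoff's bound gives
\[
 \P(N_j\geq\lambda_0u)\leq\big(e(b_2/b)^m/\lambda_0\big)^{\lambda_0u}\leq e^{-u}.
\]
So with probability at least $1-1/n$, every $N_j$ is smaller than both $\eps_nn$ and $\eps_n'n$. On this event all winsorization points lie in $[-B,B]$.

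Let $\eps\in\{\eps_n,\eps_n'\}$. On the same event, $X_{i,j}^\eps$ and $X_{i,j}^\circ$ both lie in $[-B,B]$. They agree unless $X_{i,j}$ is winsorized, which for each $j$ happens for at most $2\eps n\leq Cu$ indices. Hence \eqref{eq:close} holds with $T=S_{n,W}$ and $\hat\sigma_j=\tilde\sigma_j$, and Lemma~\ref{lem:clip} gives the bound $Cr_{n,dn}$. Finally, \eqref{eq:barrier} implies $\log(dn)=o(n^{(m-2)/(3m-2)})$, which is the statement $r_{n,dn}\to0$.
\end{proof}

\end{document}
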